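\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\title{Circle packings of mated laminations converge to the Cannon--Thurston curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gluing the two ending laminations of a doubly degenerate surface group produces a sphere and a curve which fills it. Cutting the circle at finitely many points turns the gluing into a planar map. We prove that, for groups of bounded geometry, the circle packings of these maps converge to the Cannon--Thurston curve when the cuts are made along growing balls in an orbit of the group. The same holds for the invariant sphere-filling curves of closed hyperbolic 3-manifolds, including all fibered ones. The hyperbolic structure is therefore a limit of circle packings which are computed from topological data alone. Earlier combinatorial uniformization theorems describe such limits only along subsequences and up to a quasiconformal map.
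\end{abstract}

\section{Introduction}

A Cannon--Thurston curve is a continuous surjection from the circle to the Riemann sphere which is equivariant for a Kleinian group. The first examples came from hyperbolic 3-manifolds fibering over the circle~\cite{CT}. Topologically, such a curve is obtained by drawing one lamination inside the circle, drawing another outside, and collapsing all the leaves. This construction says nothing about the conformal structure of the resulting sphere, which is what encodes the hyperbolic manifold.

There are several ways to pass from topological data of this kind to a conformal structure.
\begin{enumerate}
\item \emph{Deformation theory.} Thurston~\cite{Thu} obtained the group as a limit of quasi-Fuchsian groups. Minsky~\cite{Min94} proved that it is determined by the two laminations when the injectivity radius is bounded below.
\item \emph{Combinatorial uniformization.} One approximates the sphere by finite complexes and uniformizes these. This program was initiated by Cannon~\cite{Can94,CS}, and it was carried out with circle packings by Bonk--Kleiner~\cite{BK} and Ha\"issinsky~\cite{Hai}. Under bounded valence and a condition on combinatorial moduli, the packings have subsequential limits, and the limits are correct up to a quasiconformal map.
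\item \emph{Discrete embeddings of random matings.} If the laminations are Brownian, their mating is an SLE curve on a Liouville quantum gravity surface~\cite{DMS}. In this case discrete embeddings are known to converge to the exact conformal structure. See~\cite{GMS} for the Tutte embedding of the mated-CRT map and~\cite{HY} for the circle packing of tree-weighted maps.
\end{enumerate}

The second approach leaves open whether the packings converge, and whether the limit is the true conformal structure. This does not follow from self-similarity. For instance, the rescaled packings of a doubly periodic triangulation converge to a real-linear map, which need not be conformal. Nor does it follow from Cannon's conjecture, recently proved in~\cite{OAI}, which asserts that a Kleinian action exists. Luo and Zhang~\cite{LZ} proved convergence for a class of subdivision rules whose limits are infinite circle packings. We know of no convergence theorem for a group whose limit set is the whole sphere.

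In this paper we answer both questions affirmatively for Cannon--Thurston curves, using the same planar maps as in the Brownian setting. This adds an entry to the dictionary of Calegari and Loukidou~\cite{CL} between these curves and SLE.

\subsection{Background and context}

\subsubsection{Laminations and matings}

By a \emph{lamination} we mean a closed equivalence relation on $S^1$ with finite classes, whose Euclidean convex hulls partition the closed unit disk $\D$. The hulls are called \emph{tiles} and their sides are called \emph{leaves}. The lift of a minimal filling geodesic lamination of a closed surface, drawn in the Klein model, is an example.

\begin{definition}\label{def:mating}
A continuous surjection $\eta:S^1\to\Chat$ is a \emph{mating} of the laminations $\Lambda^+,\Lambda^-$ if no point lies in a non-trivial class of both, and $\eta(x)=\eta(y)$ exactly when $x,y$ are equivalent under $\Lambda^+$ or $\Lambda^-$. A point of $S^1$ is \emph{regular} if both of its classes are trivial.
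\end{definition}

Let $\Sigma$ be the sphere made of two copies $\D^\pm$ of $\D$ glued along $S^1$, with $\Lambda^\pm$ drawn in $\D^\pm$. We extend $\eta$ to $\pi:\Sigma\to\Chat$ by making it constant on tiles. A limit of tiles is contained in a tile, so $\pi$ is continuous. Its fibers are connected, so it is a uniform limit of homeomorphisms~\cite{You}. We orient $\Sigma$ so that $\pi$ has degree one. The other orientation would replace every packing below by its mirror image.

We consider a torsion-free Kleinian group $G$ which acts on $S^1$ by orientation-preserving homeomorphisms and preserves each of $\Lambda^\pm$, together with a $G$-equivariant mating $\eta$. We work in one of two settings.
\begin{enumerate}[(A)]
\item $G$ is the fundamental group of a closed oriented surface $S$, and $S^1=\partial G$. The manifold $\HH^3/G$ is doubly degenerate and its injectivity radius is bounded below. The laminations are its ending laminations and $\eta$ is the Cannon--Thurston curve. It is a mating by~\cite{CT,Min94}.
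\item $\HH^3/G$ is closed.
\end{enumerate}
A closed fibered hyperbolic manifold gives an example of (A) through its fiber group, and an example of (B) through its full fundamental group. Pseudo-Anosov flows without perfect fits give further examples of (B); see~\cite{Fen,CL}.

\subsubsection{Mated maps and their circle packings}

A \emph{marking} is a finite set $P$ of at least four regular points. It cuts $S^1$ into closed \emph{arcs}. The \emph{mated map} $M(P)$ has one vertex for each arc. Consecutive arcs are joined by an edge. For each sign $s$, two distinct non-consecutive arcs are joined by an edge, called an \emph{$s$-chord}, if a leaf of $\Lambda^s$ has an endpoint in each of them.

We draw the vertex $I$ at an interior point $x_I$ of $I$, the edges between consecutive arcs along $S^1$, and the $s$-chords as straight segments in $\D^s$. Leaves do not cross, so this embeds $M(P)$ in $\Sigma$. Every face is a convex region in one hemisphere and is bounded by a simple cycle. The barycentric subdivision $T(P)$ of $M(P)$ is thus a simplicial triangulation. We do not assume any bound on its vertex degrees.

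By the Koebe--Andreev--Thurston theorem, $T(P)$ is the oriented tangency pattern of a family $(D_v)$ of closed round disks in $\Chat$ with disjoint interiors. This \emph{circle packing} is unique up to M\"obius maps. Fix distinct regular points $y_1,y_2,y_3$, and conjugate $G$ so that $\eta$ sends them to $0,1,\infty$. A packing is \emph{normalized} if $0,1,\infty$ lie in the disks of arcs containing $y_1,y_2,y_3$, respectively. Normalized packings exist once the arcs are short enough, and their definition does not involve $\eta$.

\subsection{Main results}

Let $|\cdot|$ be the word length for any finite symmetric generating set of $G$. Let $x_0$ be any regular point, and set
\begin{equation}\label{eq:Pn}
P_n=\{hx_0:\ h\in G,\ |h|\le n\}.
\end{equation}
In setting (A) one may take for $x_0$ a fixed point of a non-trivial element of $G$. Given a normalized packing of $T(P_n)$ and $x\in S^1$, we write $c_n(x)$ for the center of the disk of an arc containing $x$.

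\begin{theorem}\label{thm:main}
Assume \emph{(A)} or \emph{(B)}. For any choice of normalized circle packings of $T(P_n)$, the following hold as $n\to\infty$:
\begin{enumerate}
\item the largest spherical diameter of a disk tends to $0$;
\item $c_n\to\eta$ uniformly on $S^1$;
\item for every $g\in G$, the M\"obius map which sends $0,1,\infty$ to $c_n(gy_1),c_n(gy_2),c_n(gy_3)$ converges to $g$.
\end{enumerate}
\end{theorem}

For a fibered manifold the maps $M(P_n)$ are determined by the monodromy, so the theorem produces the hyperbolic structure from the monodromy. By Agol's theorem~\cite{Agol}, it applies to a finite cover of every closed hyperbolic 3-manifold. Our second result holds for arbitrary markings.

\begin{theorem}\label{thm:qc}
Assume \emph{(A)} or \emph{(B)}. There is $K<\infty$ with the following property. Take any sequence of markings whose longest arc has length tending to $0$, and any normalized packings. Then along a subsequence the disks shrink uniformly and $c_n\to\phi\circ\eta$ uniformly, where $\phi$ is a $K$-quasiconformal homeomorphism of $\Chat$ fixing $0,1,\infty$.
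\end{theorem}

We do not treat manifolds with cusps or with arbitrarily short geodesics, and we obtain no rate of convergence. For doubly degenerate groups without parabolics, the missing input is Proposition~\ref{prop:fat}.

\subsection{Proof outline}

In Section~\ref{sec:cells} we study the images of the arcs under $\eta$, which we call cells. We show that each cell contains a round disk comparable to its diameter. In Section~\ref{sec:limits} we combine this with a length--area estimate to prove Theorem~\ref{thm:qc}. The use of such fatness in place of a degree bound goes back to He and Schramm~\cite{HS95,Sch}. We then show that the Beltrami differential $\mu$ of a limit $\phi$ depends only locally on the markings. For this we compare two packings of a common submap by means of~\cite{HS96}, as is also done in~\cite{HY}. Locality of the limiting dilatation also underlies the homogenization theorem of Ivrii and Markovi\'c~\cite{IM}.

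In Section~\ref{sec:rigid} we prove that $\mu=0$. The markings are not $G$-invariant, so Sullivan's theorem on invariant line fields~\cite{Sul} does not apply. We use instead Cannon's observation~\cite{Can84} that word length is locally determined. It implies that $\mu$ looks the same near two elements which have the same length and the same local type. We then magnify at a density point, following~\cite{Sul,McM}. In the limit $\mu$ becomes constant and the word length becomes a horofunction. Infinitely many elements of one horosphere have the same type, and they must all lie in one coset of a cyclic group. This is impossible.

\medskip
\noindent\textbf{Notation.} Distances, areas and the open disks $B(z,r)$ in $\Chat$ are spherical. For an open set $O\subseteq S^1$ we put
\[
V(O)=\{z:\eta^{-1}(z)\subseteq O\}=\Chat\setminus\eta(S^1\setminus O).
\]
This is an open subset of $\eta(O)$, and $V(gO)=gV(O)$ for $g\in G$. The pullback of a Beltrami differential by a M\"obius map is $g^*\mu=(\mu\circ g)\,\overline{g'}/g'$. The constants $c,C>0$ may change from line to line, and they never depend on the marking.

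\section{Preliminaries}

\subsection{Convergence of circle packing maps}

The \emph{support} of a finite packing in $\C$ is the union of its disks and its bounded interstices. The following is~\cite[Theorem 1.1]{HS96} for bounded domains. It requires no bound on the degrees.

\begin{theorem}[He--Schramm]\label{thm:HS}
Let $\Delta,\widetilde\Delta\subset\C$ be bounded simply connected domains and let $p\in\Delta$. For each $n$, consider a packing in $\Delta$ and a packing in $\widetilde\Delta$ whose tangency graphs are both the 1-skeleton of one triangulated closed disk. Let $f_n$ be an orientation-preserving homeomorphism between the supports which matches corresponding disks. Assume that:
\begin{enumerate}[(i)]
\item the radii in the first packing tend to $0$ uniformly;
\item the boundary disks of the two packings approach $\partial\Delta$ and $\partial\widetilde\Delta$ uniformly;
\item $p$ lies in the first support and $f_n(p)$ stays in a compact subset of $\widetilde\Delta$.
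\end{enumerate}
Then a subsequence of $(f_n)$ converges locally uniformly to a conformal map $\Delta\to\widetilde\Delta$.
\end{theorem}

\subsection{Kleinian groups}\label{sec:klein}

We use the following standard facts, which hold in both settings.

The group $G$ is word hyperbolic and one-ended. We write $\overline G=G\cup\partial G$. There is a continuous equivariant surjection $\iota:S^1\to\partial G$, namely the identity in (A) and $\eta$ in (B). The group has no parabolics, so the stabilizer of a point of $\Chat$ is trivial or infinite cyclic. The limit set is $\Chat$, so every orbit in $\Chat$ is dense.

Finally, Lebesgue almost every $z\in\Chat$ is \emph{conical}: a sequence in a $G$-orbit in $\HH^3$ tends to $z$ within bounded distance of a geodesic ray. This is clear in (B). In (A) it follows from the ergodicity of the geodesic flow; see~\cite{Canary,Sul}.

In setting (A) we also need the model of~\cite{Min93,Min94}. For fibered manifolds it appears in~\cite{CT}.

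\begin{theorem}[Minsky]\label{thm:model}
Assume \emph{(A)}. There is a quadratic differential on $S$, with transverse measures $|dx|$ and $|dy|$, whose Teichm\"uller geodesic stays in a compact part of moduli space and which has the following property. Give $Y=\widetilde S\times\R$ the length metric $e^{2t}dx^2+e^{-2t}dy^2+dt^2$. Then there is a $G$-equivariant quasi-isometry $F:Y\to\HH^3$, and $\eta$ is the continuous extension of $F(\cdot,t)$ for every $t$.
\end{theorem}

We write $d_t$ for the flat metric on $\widetilde S\times\{t\}$ and $X_t$ for the hyperbolic metric in its conformal class. By the compactness in the theorem, these two metrics are quasi-isometric with constants independent of $t$.

\subsection{Regular points}

\begin{lemma}\label{lem:regular}
Regular points are dense in $S^1$. For every non-empty open $O\subseteq S^1$ the set $V(O)$ is non-empty. Every $G$-orbit in $S^1$ is dense.
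\end{lemma}

\begin{proof}
The non-trivial classes of either lamination are dense. Indeed, an interior point of $\D$ close to $x\in S^1$ lies in a tile, and this tile has a vertex close to $x$. The set of points whose $\Lambda^s$-class has diameter at least $1/k$ is closed and avoids the non-trivial classes of $\Lambda^{-s}$, so it is nowhere dense. Baire's theorem gives the first claim. If $x\in O$ is regular, then $\eta(x)\in V(O)$. For any $y$, the orbit of $\eta(y)$ meets the open set $V(O)$, so the orbit of $y$ meets $O$.
\end{proof}

In particular, the longest arc of the marking~\eqref{eq:Pn} has length tending to $0$.

\section{The cells of the mated map}\label{sec:cells}

Given a marking $P$, we call $C_I=\eta(I)$ the \emph{cell} of the arc $I$. We write $d_I=\diam C_I$ and $m=m(P)=\max_I d_I$. Section~\ref{sec:incidence} relates the incidences of the cells to $M(P)$, and Section~\ref{sec:fat} controls their shapes.

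\subsection{Incidence of cells}\label{sec:incidence}

\begin{lemma}\label{lem:cells}
The following hold.
\begin{enumerate}[(i)]
\item If $z\in C_I\cap C_J$, then $I$ and $J$ are joined by a path in $M(P)$ all of whose cells contain $z$.
\item If $I$ and $J$ are vertices of a common face, then $C_I\cap C_J\ne\emptyset$.
\item The image under $\pi$ of a closed face is contained in the union of the cells of its vertices. This union has diameter at most $2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The set $\eta^{-1}(z)$ is a single class. If it is one point, then $I$ and $J$ are equal or consecutive. Otherwise we go around its tile. Successive vertices of the tile lie in arcs which are equal, consecutive, or joined by a chord.

(ii) We may assume that $I,J$ are distinct and not consecutive. Let the face lie in $\D^s$, and consider the segment $[x_I,x_J]$ in $\D^s$. The points of the segment whose tile meets $I$ form a non-empty closed set, and the same holds for $J$. If these sets intersect, we are done. If not, some point of the segment lies in a tile which meets neither arc. This tile has vertices in both components of $S^1\setminus(I\cup J)$, so one of its sides joins the two components. The corresponding $s$-chord separates $x_I$ from $x_J$. This is impossible for two vertices of one face.

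(iii) Let $w$ lie in a closed face $f\subseteq\D^s$, and suppose that the tile of $w$ meets no arc of $f$. The vertices of the tile then lie in the gaps between cyclically successive arcs of $f$. A side of the tile joining two different gaps would give an $s$-chord which separates two vertices of $f$. So all the vertices lie in one gap, say between $I$ and $J$. The chord $[x_I,x_J]$ then strictly separates the tile from $f$, a contradiction. Hence $\pi(w)$ lies in a cell of $f$. The diameter bound follows from (ii).
\end{proof}

\subsection{Cells contain round disks}\label{sec:fat}

\begin{proposition}\label{prop:fat}
There is $c>0$ such that, for every closed arc $I\subset S^1$ with non-empty interior $I^\circ$, the set $V(I^\circ)$ contains a disk of radius $c\diam\eta(I)$.
\end{proposition}

In setting (A) we first need a uniform modulus of continuity for $\eta$. The argument is a quantitative form of the one in~\cite{CT}.

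\begin{lemma}\label{lem:uniform}
Assume \emph{(A)}. For every $\e>0$ there is $\delta>0$ such that the following holds for all $(p,t)\in Y$. If an arc $J$ subtends an angle at most $\delta$ at $p$ in the metric $X_t$, then $\eta(J)$ has visual diameter at most $\e$ seen from $F(p,t)$.
\end{lemma}

\begin{proof}
Let $L$ be large. Take a $d_t$-geodesic ray from $p$ to a point of $J$, and let $q$ be its point at distance $L$ from $p$. The segment $[p,q]$ has transverse measure at least $L/2$, measured at time $t$, for one of the two foliations. Say that this holds for $e^t|dx|$.

Flat geodesics project monotonically to geodesics in the real tree dual to this foliation, and the projection is 1-Lipschitz. Choose a non-singular leaf $\ell$ which crosses $[p,q]$ at a tree distance between $L/8$ and $L/4$ from $p$. Let $H$ be the closed side of $\ell$ containing $q$. Then $d_t(p,H)\ge L/8$, and the open ball of radius $L/4$ about $q$ lies in the interior of $H$.

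The metrics $d_t$ and $X_t$ are uniformly quasi-isometric. Hence, if $L$ is large and $\delta$ is small in terms of $L$, every $d_t$-ray from $p$ to a point of $J$ meets this ball. Both sides of $\ell$ are convex, so the ray then remains in $H$. It follows that $\eta(J)$ lies in the limit set of $F(H\times\R)$.

A path in $Y$ of length $R$ starting at $(p,t)$ projects to a path of $d_t$-length at most $Re^R$. So the distance from $(p,t)$ to $H\times\R$ tends to infinity with $L$, uniformly in $(p,t)$.

It remains to see that $F(H\times\R)$ is uniformly quasiconvex, since a quasiconvex set far from a point has small visual diameter. The leaf $\ell$ projects isometrically onto a line in the tree dual to $|dy|$. Send each point outside $H$ to this tree, then to the nearest point of the line, and then back to $\ell$. Together with the identity on $H$, this is a retraction $\widetilde S\to H$ which increases neither transverse measure. Its product with the identity of $\R$ is a 1-Lipschitz retraction $Y\to H\times\R$. Any two points of $H\times\R$ are therefore joined within it by a geodesic of $Y$. Quasiconvexity of its image follows from the Morse lemma.
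\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fat}]
It suffices to find $c>0$ such that, for every M\"obius map $A$ and every arc $I$,
\begin{equation}\label{eq:fat}
\diam A\eta(I)\ge1\quad\Longrightarrow\quad AV(I^\circ)\text{ contains a disk of radius }c.
\end{equation}
Indeed, rotate the sphere so that $0\in\eta(I)$, and take $A(w)=w/\lambda$, where $\lambda=\diam\eta(I)/\diam\Chat$. Then $\diam A\eta(I)\ge 1$ and $A$ is $\lambda^{-1}$-Lipschitz. So~\eqref{eq:fat} gives a disk of radius $c\lambda$ in $V(I^\circ)$.

In setting (B), write $A=kg$ with $g\in G$ and $k$ in a fixed compact set. The diameter of $\eta(gI)$ is bounded below. By uniform continuity of $\eta$, so is the length of $gI$. Thus $gI^\circ$ contains one of finitely many fixed open arcs $O_j$. Each $V(O_j)$ contains a disk by Lemma~\ref{lem:regular}, and~\eqref{eq:fat} follows.

In setting (A), the pullback of the spherical metric by $A$ is the visual metric of a point $w\in\HH^3$. Choose $(p,t)$ with $F(p,t)$ at bounded distance from $w$. Visual metrics of points at bounded distance are uniformly bi-Lipschitz. By Lemma~\ref{lem:uniform}, the $X_t$-angle of $I$ at $p$ is therefore bounded below. Move $p$ a bounded distance towards the visual midpoint of $I$, to a point $p'$ at which $S^1\setminus I^\circ$ subtends an angle at most the constant $\delta$ of Lemma~\ref{lem:uniform} for $\e=1$. Then $V(I^\circ)$ contains a hemisphere as seen from $F(p',t)$. This point is at bounded distance from $w$, which proves~\eqref{eq:fat}.
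\end{proof}

The sets $V(I^\circ)\subseteq C_I$ are disjoint for distinct arcs of a marking. Comparing areas, we obtain
\begin{equation}\label{eq:sum}
\sum_{I:\ C_I\cap\overline{B(z,2r)}\ne\emptyset}d_I^2\le Cr^2\qquad\text{whenever } m\le r.
\end{equation}

\section{Subsequential limits of the circle packings}\label{sec:limits}

Given a normalized packing of $T(P)$, we choose an orientation-preserving homeomorphism $\psi:\Sigma\to\Chat$ as follows. It sends each vertex $v$ of $T(P)$ to the center of $D_v$, and each edge to the two radii which end at the point of tangency. Then $D_v$ lies in the image of the closed star of $v$. We write $r_v$ for the radius of $D_v$, and define
\[
\nu=\sum_v\area(D_v)\,\delta_{\pi(v)}.
\]
The total mass of $\nu$ is at most $\area(\Chat)$. In Section~\ref{sec:compact} we prove the following statement, which contains Theorem~\ref{thm:qc}. In Section~\ref{sec:local} we show that the limits are locally determined.

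\begin{proposition}\label{prop:compact}
Consider markings whose longest arc has length tending to $0$, with associated maps $\psi_n$. Along a subsequence, the disks shrink uniformly and $\psi_n\to\phi\circ\pi$ uniformly. Here $\phi$ is a $K$-quasiconformal homeomorphism fixing $0,1,\infty$, and $K$ does not depend on the markings.
\end{proposition}

\subsection{The length--area estimate and compactness}\label{sec:compact}

\begin{lemma}\label{lem:LA}
There are $C,r_0>0$ such that, for $z\in\Chat$ and $4m<r\le r_0$,
\[
\diam\psi\big(\pi^{-1}B(z,r/2)\big)\le C\,\nu\big(B(z,3r)\setminus B(z,r/2)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $s\in[r,2r]$, let $H_s$ be the subgraph of $M(P)$ induced by the arcs whose cells meet $\partial B(z,s)$. These cells cover the circle $\partial B(z,s)$, which is connected. By Lemma~\ref{lem:cells}(i), $H_s$ is connected. Each vertex and each edge of $H_s$ is a vertex of $T(P)$. Let $L(s)$ be the sum of the corresponding radii $r_v$. Then $\psi(H_s)$ lies in a connected union of these disks, and hence in a closed disk $B_s$ of radius $2L(s)$.

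Put $p_v=d_I$ if $v$ is an arc $I$, and $p_v=\min(d_I,d_J)$ if $v$ is an edge between $I$ and $J$. The set of $s$ for which $v$ belongs to $H_s$ has length at most $p_v$. Let $W$ be the set of $v$ which belong to some $H_s$.

The graph $M(P)$ is a union of two outerplanar graphs, so its edges can be oriented with out-degrees at most four. Charging each edge to its tail and using~\eqref{eq:sum}, we get $\sum_{v\in W}p_v^2\le Cr^2$. By Lemma~\ref{lem:cells}(iii), for $v\in W$ the point $\pi(v)$ lies in the annulus $\mathcal A=B(z,3r)\setminus B(z,r/2)$. Since $r_v^2\le C\area(D_v)$, the Cauchy--Schwarz inequality gives
\[
\int_r^{2r}L(s)\,ds\le\sum_{v\in W}r_vp_v\le Cr\,\nu(\mathcal A)^{1/2}.
\]
Fix $s$ with $L(s)\le C\nu(\mathcal A)^{1/2}$. We may assume that $B_s$ contains at most one of $0,1,\infty$, since otherwise the lemma holds with a larger constant.

An arc which is not in $H_s$ is \emph{inner} or \emph{outer}, according to the side of $\partial B(z,s)$ on which its cell lies. Let $U_{\rm in}$ and $U_{\rm out}$ be the unions of the open stars in $M(P)$ of the inner and of the outer arcs. They are disjoint by Lemma~\ref{lem:cells}(ii). Thus $\Sigma\setminus H_s$ is the disjoint union of the following open sets: $U_{\rm in}$, $U_{\rm out}$, and the open faces with all vertices in $H_s$. The connected set $\Chat\setminus B_s$ lies in the image under $\psi$ of one of them.

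If $r_0$ is small, at least two of the three arcs used in the normalization are outer. Their disks lie in $\psi(U_{\rm out})$, which therefore contains two of $0,1,\infty$. Hence $\Chat\setminus B_s\subseteq\psi(U_{\rm out})$, and so $\psi(U_{\rm in})\subseteq B_s$. Finally, $\pi^{-1}B(z,r/2)\subseteq U_{\rm in}$ by Lemma~\ref{lem:cells}(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
The annuli in Lemma~\ref{lem:LA} with $r=8^{-k}r_0$, $1\le k\le N$, are disjoint. One of them has $\nu_n$-mass at most $C/N$. Therefore
\[
\limsup_{n\to\infty}\ \sup_z\ \diam\psi_n\big(\pi^{-1}B(z,8^{-N}r_0/2)\big)\le CN^{-1/2}.
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $(\psi_n)$ converges uniformly. The limit is constant on the fibers of $\pi$, so it equals $\phi\circ\pi$ for a continuous map $\phi$ of degree one. By Lemma~\ref{lem:cells}(iii), the stars in $T(P_n)$ have uniformly small images under $\pi$. Hence
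\begin{equation}\label{eq:close}
\max_v\ \diam\big(D_v\cup\{\phi(\pi(v))\}\big)\longrightarrow0.
\end{equation}
In particular $\phi$ fixes $0,1,\infty$.

Pass to a further subsequence along which $\nu_n$ converges weakly to a finite measure $\nu_\infty$. For $r\le r_0$ we have
\begin{equation}\label{eq:dist}
\big(\diam\phi(B(z,r/2))\big)^2\le C\,\nu_\infty(B(z,4r))\le C\area\phi\big(\overline{B(z,4r)}\big).
\end{equation}
The first inequality is the limit of Lemma~\ref{lem:LA}. The second follows from~\eqref{eq:close}, because the disks have disjoint interiors.

Regard $\phi$ as a map into $\R^3$, and mollify it at scale $\e$ in local coordinates. By the first inequality in~\eqref{eq:dist}, the squared gradient of the mollification at $z$ is at most $C\e^{-2}\nu_\infty(B(z,C\e))$. Its integral is bounded uniformly in $\e$, so $\phi\in W^{1,2}$. Moreover, $\limsup_{r\to0}r^{-2}\nu_\infty(B(z,r))<\infty$ almost everywhere, so $\phi$ is almost everywhere differentiable by Stepanov's theorem. At a point of differentiability, \eqref{eq:dist} gives $\|D\phi\|^2\le K|J_\phi|$, where $J_\phi$ is the Jacobian and $K$ depends only on $C$.

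A uniform limit of homeomorphisms between spheres has connected fibers~\cite{Why}. So $\phi\circ\pi$ has connected fibers, and hence so does $\phi$. A point where $J_\phi\ne0$ is isolated in its fiber, so it is the whole fiber. The sign of $J_\phi$ there is then the degree of $\phi$, which is one. Thus $\phi$ is $K$-quasiregular. By Stoilow factorization~\cite{AIM}, a quasiregular map of degree one is a quasiconformal homeomorphism.
\end{proof}

\subsection{The limit is locally determined}\label{sec:local}

Fix a subsequence as in Proposition~\ref{prop:compact}, and let $\mu$ be the Beltrami differential of $\phi$.

\begin{proposition}\label{prop:local}
Let $\gamma\in G$ and let $O\subseteq S^1$ be open. Suppose that $\gamma(P_n\cap O)=P_n\cap\gamma O$ for all large $n$ in the subsequence. Then $\gamma^*\mu=\mu$ almost everywhere on $V(O)$.
\end{proposition}

\begin{proof}
Let $z\in V(O)$. It suffices to show that $\chi=\phi\circ\gamma\circ\phi^{-1}$ is conformal near $\phi(z)$.

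\emph{Step 1: a common submap.} Let $N\subset V(O)$ be a compact neighborhood of $z$. Then $\eta^{-1}(N)$ is a compact subset of $O$. For large $n$, every arc whose cell meets $N$ lies in $O$, and every arc whose cell meets $\gamma N$ lies in $\gamma O$. So $\gamma$ is a bijection between these two families of arcs. It preserves consecutive pairs and the chords of each sign.

The faces of $M(P_n)$ in $\D^s$ are exactly the chordless cycles of the outerplanar graph drawn in $\D^s$. Hence $\gamma$ also matches the faces with all vertices in the two families. It preserves cyclic orders, so it induces an orientation-preserving isomorphism $v\mapsto\gamma v$ between the corresponding parts of $T(P_n)$.

By Lemma~\ref{lem:cells}(iii), for large $n$ the first part contains the star of every $v$ with $\pi(v)$ in a fixed smaller neighborhood $N'$ of $z$. The same lemma shows that $\pi(\gamma v)$ is within $o(1)$ of $\gamma\pi(v)$. By~\eqref{eq:close},
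\begin{equation}\label{eq:match}
\diam\big(D_{\gamma v}\cup\chi(D_v)\big)\longrightarrow0\qquad\text{uniformly over such }v.
\end{equation}

\emph{Step 2: a triangulated disk.} Let $\Delta$ be a small round disk about $\phi(z)$ whose closure lies in the interior of $\phi(N')$. Let $\widetilde\Delta=\chi(\Delta)$. After rotating the sphere, separately in the source and in the target, both are bounded Jordan domains in $\C$. Call a vertex $v$ \emph{good} if $D_v\subset\Delta$ and $D_{\gamma v}\subset\widetilde\Delta$.

Fix a triangle of $T(P_n)$ whose image under $\psi_n$ contains $\phi(z)$. For large $n$ its vertices are good. Among the simple cycles of good vertices which enclose this triangle, choose one enclosing the largest number of triangles. Let $Q_n$ be the triangulated disk which it bounds. The cycle and its image under $\gamma$ are drawn in the simply connected domains $\Delta$ and $\widetilde\Delta$, so all vertices of $Q_n$ are good.

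By maximality, no edge outside $Q_n$ joins two of its vertices. So both $(D_v)_{v\in Q_n}$ and $(D_{\gamma v})_{v\in Q_n}$ have the 1-skeleton of $Q_n$ as their tangency graph. Also, the triangle outside any boundary edge of $Q_n$ has a vertex which is not good, since otherwise it could be added to $Q_n$. By~\eqref{eq:close} and~\eqref{eq:match}, the boundary disks of the two packings therefore approach $\partial\Delta$ and $\partial\widetilde\Delta$.

Theorem~\ref{thm:HS} now applies with $p=\phi(z)$. By~\eqref{eq:match} its limit map is $\chi$, so $\chi$ is conformal on $\Delta$.
\end{proof}

\section{Convergence to the Cannon--Thurston curve}\label{sec:rigid}

In this section $P_n$ is the marking~\eqref{eq:Pn}. We fix a subsequential limit $\phi$ with Beltrami differential $\mu$. In Section~\ref{sec:types} we find many partial symmetries of $\mu$. In Section~\ref{sec:blowup} we show that they force $\mu$ to vanish.

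\subsection{Partial symmetries from the word metric}\label{sec:types}

\begin{lemma}\label{lem:type}
Let $\zeta\in\partial G$, and let $O\subseteq S^1$ be open with $\zeta\notin\iota(\overline O)$. There are an open neighborhood $\cN$ of $\zeta$ in $\overline G$ and an integer $R$ such that the following holds. Suppose that $g_1,g_2\in G$ satisfy
\[
g_1^{-1},g_2^{-1}\in\cN\qquad\text{and}\qquad |g_1w|=|g_2w|\ \text{ whenever }|w|\le R.
\]
Then $g_1^*\mu=g_2^*\mu$ almost everywhere on $V(O)$.
\end{lemma}

\begin{proof}
Choose open neighborhoods $\cN,\cN'$ of $\zeta$ with $\overline{\cN}\subset\cN'$ and $\overline{\cN'}\cap\iota(\overline O)=\emptyset$. In a hyperbolic group, all geodesics between two disjoint closed subsets of $\overline G$ meet a fixed ball. So we can choose $R$ such that the ball $\mathsf B=\{w:|w|\le R\}$ meets every geodesic from $\cN$ to $\overline G\setminus\cN'$, and every geodesic from $\cN'$ to $\iota(O)$.

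For $h\in G\setminus\cN'$, the distance from $g_i^{-1}$ to $h$ is
\[
|g_ih|=\min_{w\in\mathsf B}\big(|g_iw|+|w^{-1}h|\big).
\]
Hence
\begin{equation}\label{eq:samelength}
|g_1h|=|g_2h|\qquad\text{for all }h\in G\setminus\cN'.
\end{equation}

Let $E_n$ be the set of $x\in O$ such that exactly one of $g_1x,g_2x$ lies in $P_n$. We claim that $\#E_n$ is bounded in $n$. Suppose for instance that $g_1x\in P_n$ and $g_2x\notin P_n$. Then $x=hx_0$ for some $h$ with $|g_1h|\le n<|g_2h|$. With $k=|g_1|=|g_2|$, this gives $\big||h|-n\big|\le k$. By~\eqref{eq:samelength} it also gives $h\in\cN'$.

Fix a geodesic ray $\alpha$ from the identity to $\iota(x_0)$. The ray $h\alpha$ runs from $h\in\cN'$ to $\iota(x)\in\iota(O)$, so it meets $\mathsf B$. Thus $h^{-1}$ is within distance $R$ of $\alpha(t)$ for an integer $t$ with $|t-n|\le k+R$. There are at most $(2k+2R+1)\,\#\mathsf B$ such elements $h$, which proves the claim.

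Pass to a further subsequence, which does not change $\mu$, along which $E_n$ accumulates only on a finite set $E$. Let $O'$ be obtained by removing from $O$ a closed neighborhood of $E$. For large $n$, the element $\gamma=g_2g_1^{-1}$ maps $P_n\cap g_1O'$ onto $P_n\cap g_2O'$. By Proposition~\ref{prop:local}, $\gamma^*\mu=\mu$ on $g_1V(O')$. Equivalently, $g_2^*\mu=g_1^*\mu$ on $V(O')$. Countably many of the sets $V(O')$ cover $V(O)\setminus\eta(E)$, and $\eta(E)$ is finite.
\end{proof}

\subsection{The Beltrami differential vanishes}\label{sec:blowup}

\begin{proposition}\label{prop:zero}
We have $\mu=0$ almost everywhere.
\end{proposition}

\begin{proof}
Suppose not. By Section~\ref{sec:klein}, there is a conical point $z\in\C$ at which $\mu$ is approximately continuous and $\beta:=\mu(z)\neq0$.

\emph{Step 1: magnification.} Since $z$ is conical, there are $g_j\in G$ of the form $g_j=A_j\circ k_j$, where $A_j(w)=z+t_jw$ with $t_j\downarrow0$, and the M\"obius maps $k_j$ stay in a compact set. We may assume that $k_j\to k$. By approximate continuity, $A_j^*\mu$ converges in measure to the constant $\beta$. Hence
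\begin{equation}\label{eq:blow}
g_j^*\mu\longrightarrow k^*\beta\qquad\text{in measure on }\Chat.
\end{equation}
Passing to a subsequence, we may also assume that $g_j^{-1}\to\zeta\in\partial G$ and that the limit
\[
b(h)=\lim_{j\to\infty}\big(|g_jh|-|g_j|\big)
\]
exists for every $h\in G$. Each of these integer sequences is eventually constant.

\emph{Step 2: the horosphere $Z=\{h:b(h)=0\}$.} In terms of the Gromov product at the identity, $b(h)=|h|-2(\zeta\,|\,h)+O(1)$. So $b\to-\infty$ along any quasigeodesic ray which converges to $\zeta$, and $b\to+\infty$ along any other quasigeodesic ray.

This has two consequences. First, the sets $\{b<0\}$ and $\{b>0\}$ are infinite. They are separated by $Z$, because $b$ is integer-valued and 1-Lipschitz. Since $G$ is one-ended, $Z$ is infinite. Second, for $a\ne1$ and $u\in G$, the sequence $(a^lu)_{l\in\mathbb Z}$ is a quasigeodesic. Therefore
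\begin{equation}\label{eq:coset}
Z\cap\langle a\rangle u\ \text{ is finite for all }a,u\in G.
\end{equation}

\emph{Step 3: symmetries of the limit.} For $u\in Z$ we have $|b(uw)|\le|w|$. By compactness, we can choose distinct $u_1,u_2,\ldots\in Z$ such that $u_i^{-1}\zeta$ converges to some $\zeta_*\in\partial G$ and the functions $w\mapsto b(u_iw)$ converge pointwise. Choose an open arc $O$ with $\zeta_*\notin\iota(\overline O)$. Let $\cN$ and $R$ be given by Lemma~\ref{lem:type} for $\zeta_*$ and $O$. After discarding finitely many terms, $u_i^{-1}\zeta\in\cN$ for all $i$, and $b(u_iw)$ does not depend on $i$ for $|w|\le R$.

Fix $i$. For large $j$, the inverses of $g_ju_i$ and $g_ju_1$ lie in $\cN$, and
\[
|g_ju_iw|=|g_j|+b(u_iw)=|g_j|+b(u_1w)=|g_ju_1w|\qquad\text{for }|w|\le R.
\]
Lemma~\ref{lem:type} gives $u_i^*g_j^*\mu=u_1^*g_j^*\mu$ on $V(O)$. Letting $j\to\infty$ and using~\eqref{eq:blow}, we get
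\[
(ku_i)^*\beta=(ku_1)^*\beta\qquad\text{on }V(O).
\]
The set $V(O)$ is open, and it is non-empty by Lemma~\ref{lem:regular}. So the M\"obius map $f=ku_iu_1^{-1}k^{-1}$ satisfies $f^*\beta=\beta$ on an open set. As $\beta\ne0$, the derivative $f'$ is real there. It is therefore constant, and $f$ fixes $\infty$.

Thus every $u_iu_1^{-1}$ fixes the point $k^{-1}(\infty)$. The stabilizer of this point in $G$ is a cyclic group $\langle a\rangle$, possibly trivial. So the infinitely many elements $u_i\in Z$ all lie in $\langle a\rangle u_1$. This contradicts~\eqref{eq:coset}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:regular} and Proposition~\ref{prop:compact}, every subsequence has a further subsequence along which the disks shrink and $\psi_n\to\phi\circ\pi$. By Proposition~\ref{prop:zero}, $\phi$ is a M\"obius map. It fixes $0,1,\infty$, so it is the identity. Hence the disks shrink and $\psi_n\to\pi$ uniformly along the full sequence.

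For $x\in S^1$ we have $c_n(x)=\psi_n(x_I)$, where $I$ is an arc containing $x$, and $\pi(x_I)=\eta(x_I)$ is within $m(P_n)$ of $\eta(x)$. This proves the first two assertions. For the third, note that $c_n(gy_j)\to\eta(gy_j)=g\eta(y_j)$ for $j=1,2,3$.
\end{proof}

\end{document}
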